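\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=70pt]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\setlist[enumerate]{label=\upshape(\alph*)}
\numberwithin{equation}{section}
\renewcommand{\theequation}{\thesection-\arabic{equation}}
\renewcommand{\thesubsection}{\thesection\Alph{subsection}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{convention}[theorem]{Convention}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sk}{\mathcal{S}}
\newcommand{\Mod}{\mathrm{Mod}}
\newcommand{\Push}{\mathrm{Push}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\id}{\mathrm{id}}

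\begin{document}
\title{The AMU conjecture in genus one and for surface braids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Andersen, Masbaum and Ueno conjectured that pseudo-Anosov mapping classes have infinite order in the quantum representations of large level. We prove this for $\mathrm{SU}(2)$, at all large levels, for tori with any number of holes. In higher genus we prove it for all mapping classes that have no pseudo-Anosov part once the holes are filled, and in particular for surface braids. This reduces the $\mathrm{SU}(2)$ conjecture to closed surfaces. The proof degenerates the quantum representations to the Temperley--Lieb calculus at a root of unity of small order.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\Sigma_{g,b}$ be a compact connected oriented surface of genus $g$ with $b$ boundary components, and let $\Mod(\Sigma_{g,b})$ be its mapping class group relative to the boundary. For every level $r$ and every coloring of the boundary, the $\mathrm{SU}(2)$ Witten--Reshetikhin--Turaev theory gives a projective representation of this group. Dehn twists have finite order in these representations, and hence so does every class without a pseudo-Anosov part. The \emph{AMU conjecture} \cite{AMU} predicts the converse: if $f$ has a pseudo-Anosov part, then for every large $r$ there is a coloring for which $f$ has infinite order. (It was first posed for pseudo-Anosov $f$. We allow pseudo-Anosov parts, as in \cite{Det}.)

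Our main result, Theorem \ref{thm:main}, proves the conjecture in the following cases.
\begin{enumerate}
\item For all $f$, if $g\leq 1$ and $b$ is arbitrary.
\item For all $f$ whose image in $\Mod(\Sigma_{g,0})$ has no pseudo-Anosov part, if $g\geq 2$.
\end{enumerate}
Thus the conjecture for $\Sigma_{g,0}$ implies it for all $\Sigma_{g,b}$. The results hold at even and at odd levels, and also for the $\mathrm{SO}(3)$ theory.

Filling one hole at a time reduces the theorem to classes $\Push(\gamma)t$, where $t$ is a multitwist and $\Push(\gamma)$ pushes a hole along a loop $\gamma$. The difficult case is when $\gamma$ crosses the twisting curves. We treat it in three steps.

In Section \ref{sec:annular} we prove an identity that resembles a construction of Sutton--Tubbenhauer--Wedrich--Zhu \cite[Section 3B]{STWZ}. They write down a projector in the semisimple Temperley--Lieb calculus as a sum of loops with singular coefficients, show that the sum is nevertheless integral, and then specialize it to a non-semisimple situation. Our identity is for strands crossing a torus. For two strands the outcome is
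\begin{equation}\label{eq:intro}
(c^{2}-\delta^{2})\,\id_{2}=c\,(\alpha_{0}\bar\alpha_{1}+\alpha_{1}\bar\alpha_{0})-\delta\,(\alpha_{0}\bar\alpha_{0}+\alpha_{1}\bar\alpha_{1}).
\end{equation}
Here $\delta$ is the circle value, $c$ is a curve on the torus, $\alpha_{0},\alpha_{1}$ are the two cups in an annulus along $c$, and $\bar\alpha_{0},\bar\alpha_{1}$ are the corresponding caps. The Jones--Wenzl projector $\id_{2}-\delta^{-1}\alpha_{0}\bar\alpha_{0}$ has a pole at $\delta=0$, but \eqref{eq:intro} does not. We then divide a Dehn twist, viewed as a function of $c$, by the polynomial on the left. The quotient is large and concentrated near a few walls.

In Section \ref{sec:classical} we compute what the walls contribute. Only the nilpotent part of the holonomy around $c$ survives there, and we show that its contribution is non-zero.

In Section \ref{sec:main} we deduce that certain traces exceed the dimension by a positive power of $r$, which forces infinite order.

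\subsection*{Some history and related work}
The conjecture was proved for the four-holed sphere in \cite{AMU}, and for the one-holed torus in the $\mathrm{SO}(3)$ theory by Santharoubane \cite{San12}. Some classes on spheres with more holes are covered by \cite{EJ} and \cite{San17}. Koberda--Santharoubane \cite{KS} brought in point-pushing maps, and March\'e--Santharoubane \cite{MS} settled those along Euler-incompressible loops. Their limits of state sums on $\Sigma\times S^{1}$ are the closest precursor of our method.

Detcherry--Kalfagianni \cite{DK} showed that exponential growth of Turaev--Viro invariants, as predicted in \cite{CY}, implies the conjecture at odd levels, and obtained infinite families of examples. Detcherry \cite{Det} recently proved it at prime levels for the derived subgroup of the Johnson kernel.

\subsection*{Further directions}
We do not settle the conjecture for closed surfaces of genus at least two, where there is no hole to fill. Nor do we treat its version for $\mathrm{SU}(N)$ with $N>2$.

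\subsection*{Further remarks}
\begin{enumerate}
\item From \cite{STWZ} we take the non-semisimple setting used at even levels, and we do not need the mixed projectors themselves. The main results that we quote are Thurston's positivity theorem, the Chebyshev--Frobenius homomorphism and the Gram determinant of type B. They are stated where they are needed.
\item At odd levels we use the root of unity of \cite{CY}. At even levels we use roots that approach a non-semisimple value of the parameter, and this is where integrality is indispensable. For generic parameters, the skein category of the torus is described in \cite{GJV}.
\end{enumerate}

\section{Preliminaries}

Throughout, $\Sigma=\Sigma_{g,b}$ has negative Euler characteristic, and $d=3g-3+b$. Implied constants never depend on $r$.

\subsection{Quantum representations}
We follow \cite{BHMV}. For even $r$ we use the $\mathrm{SU}(2)$ theory, with $A$ a primitive $4r$th root of unity. For odd $r$ we use the $\mathrm{SO}(3)$ theory, with $A$ a primitive $2r$th root of unity. We put $q=A^{2}$ and $\delta=-q-q^{-1}$.

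Colors are shifted: color $n$ means the Jones--Wenzl projector on $n-1$ strands. Boundary colors are always odd. For odd $r$ the $\mathrm{SU}(2)$ representation is then the tensor product of an $\mathrm{SO}(3)$ representation and a representation with finite image \cite[Theorem 1.5]{BHMV}, so our choice loses nothing.

On the subspace where a simple closed curve $c$ has color $n$, its curve operator, also written $c$, and its Dehn twist $t_{c}$ act by
\begin{equation}\label{eq:eigen}
c=-q^{n}-q^{-n},\qquad t_{c}=(-1)^{n-1}A^{n^{2}-1}.
\end{equation}
We lift every mapping class to a product of these twist operators. The lift is unique up to a root of unity, and its determinant is a root of unity.

\begin{definition}
A mapping class is \emph{expanding} if for every large $r$ there are a root $A$ and a boundary coloring for which it has an eigenvalue of absolute value greater than $1$.
\end{definition}

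\begin{lemma}\label{lem:basic}
\leavevmode
\begin{enumerate}
\item An expanding class satisfies the conclusion of the AMU conjecture, for every choice of $A$.
\item Being expanding is unaffected by conjugation, by taking a positive power, and by composing with a Dehn twist along an invariant curve.
\item If $f$ becomes expanding when a hole is filled, then $f$ is expanding.
\end{enumerate}
\end{lemma}

\begin{proof}
A matrix of finite projective order whose determinant is a root of unity has all its eigenvalues on the unit circle. The order is invariant under Galois conjugation, so (a) follows. Part (b) holds because Dehn twists have finite order. For (c), give the hole color $1$.
\end{proof}

\subsection{Skein modules}
Let $\Sk(M)$ be the Kauffman bracket skein module of an oriented $3$-manifold $M$ over $\C[A^{\pm1}]$, and let $\Sk_{\xi}(M)$ be its specialization at $A=\xi$. We write $\Sk(\Sigma)$ for $\Sk(\Sigma\times[0,1])$. These modules are graded by $H_{1}(M;\Z/2)$, and we call elements of degree zero \emph{even}.

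For $\epsilon=\pm1$, the algebra $\Sk_{\epsilon}(M)$ is the ring of $\mathrm{SL}_{2}(\C)$-characters of $\pi_{1}(M)$, with a knot corresponding to $\pm$ its trace \cite{Bul}, \cite{PS}. For $\epsilon=1$ this uses a spin structure \cite{Bar}. On a surface, the identifications for $\epsilon=1$ and $\epsilon=-1$ differ on a multicurve by the value of the quadratic form of the spin structure on its homology class. Hence they agree on even multicurves.

Define $T_{a}$ by $T_{a}(\lambda+\lambda^{-1})=\lambda^{a}+\lambda^{-a}$. A \emph{bracelet} is a product $\prod_{c}T_{a_{c}}(c)$, with $a_{c}\geq1$, over disjoint, non-contractible and pairwise non-isotopic simple closed curves. Bracelets form a basis of $\Sk_{1}(\Sigma)$. Call an element \emph{positive} if its coefficients are non-negative integers.

\begin{proposition}[{\cite[Theorems 1 and 2]{Thu}}]\label{prop:thurston}
Products of positive elements are positive. For every loop $\gamma$, one of $\pm\tr(\gamma)$ is positive.\qed
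\end{proposition}

A complete hyperbolic structure of finite area defines a character of $\Sk_{1}(\Sigma)$. It sends a simple closed curve of length $l$ to $2\cosh(l/2)$, so it sends every bracelet to a positive number. We write $\tau(x)$ for the coefficient of the empty bracelet in $x$, after setting all boundary curves equal to $2$. For positive $x,y$ we have $\tau(xy)\geq\tau(x)\tau(y)$.

Next, consider $\Sigma\times S^{1}$. On a torus $c\times S^{1}$, let $(a,b)_{T}$ be $T_{\gcd(a,b)}$ applied to the simple curve in the direction $a[c]+b[S^{1}]$, with $(0,0)_{T}=2$. A \emph{weighted multicurve} is a union $\prod_{c}(a_{c},b_{c})_{T}$, where $c$ runs over the curves of a pants decomposition of $\Sigma$, boundary included.

\begin{lemma}\label{lem:span}
Weighted multicurves span $\Sk(\Sigma\times S^{1})$. For even $x\in\Sk_{\epsilon}(\Sigma\times S^{1})$, let $\bar x\in\Sk_{1}(\Sigma)$ be its restriction to the representations that are trivial on $S^{1}$. Then an even weighted multicurve restricts to $\prod_{c}\epsilon^{a_{c}b_{c}}T_{a_{c}}(c)$.
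\end{lemma}

\begin{proof}
The first claim is proved as in \cite{MS}. Project a link to $\Sigma$. Over each double point, slide the two strands together along the fiber and resolve the crossing. Components over contractible curves are then polynomials in the fiber. So everything can be moved into thickened tori over a pants decomposition, and there the $(a,b)_{T}$ span \cite{FG}.

For the second claim, the fiber $(0,1)_{T}$ restricts to $2\eta$, with the same sign $\eta$ on all tori, and $(a,b)_{T}$ restricts to $\pm T_{a}(c)$. The product-to-sum formula of \cite{FG} reads
\[
(0,1)_{T}(a,b)_{T}=\epsilon^{a}\big((a,b+1)_{T}+(a,b-1)_{T}\big),
\]
which forces this sign to be $(\eta\epsilon^{a})^{b}$. Finally, $\sum_{c}b_{c}$ is even.
\end{proof}

\subsection{State sums}\label{sub:state}
From now on every boundary component of $\Sigma$ has a color $n\equiv1\bmod 8$ with $|n-r/2|\leq4$. Fill the boundary of $\Sigma\times S^{1}$ with solid tori $D^{2}\times S^{1}$ whose cores have these colors. For an even skein $w$, let $Z(w)$ be the invariant of $w$ in the resulting manifold, multiplied by $2^{g}$ if $r$ is odd.

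We recall how to compute $Z$ on a weighted multicurve, cf.\ \cite{MS}. Take the vector space with orthonormal basis $e_{1},\dots,e_{r-1}$, and extend the notation by $e_{-n}=-e_{n}$ and $e_{n+2r}=e_{n}$. To a weighted curve we assign the operator
\begin{equation}\label{eq:operator}
(a,b)_{T}\,e_{n}=(-1)^{a}A^{ab}\big(q^{an}e_{n+b}+q^{-an}e_{n-b}\big).
\end{equation}
To a pair of pants we assign the fusion tensor $N$. Its entry $N(n_{1},n_{2},n_{3})$ is $1$ if the $n_{i}$ satisfy the strict triangle inequalities and have an odd sum less than $2r$, and is $0$ otherwise. Then $Z(w)$ is the contraction of these tensors.

\begin{remark}
For odd $r$ this needs a justification. The involution $\sigma\colon e_{n}\mapsto e_{r-n}$ then commutes with \eqref{eq:operator}, and it can be moved from one leg of $N$ to another. The $\mathrm{SO}(3)$ invariant is the contraction with $N(1+\sigma)$ in place of $N$ and a factor $1/2$ for each interior curve. On expanding, the $\sigma$ cancel in pairs, and terms with an odd number of them vanish by parity. There are $d-g+1$ pairs of pants, which leaves the factor $2^{-g}$.
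\end{remark}

Let $\Delta\subset[0,1]^{d}$ be the polytope with one coordinate $x_{c}$ for each interior curve, defined by the triangle inequalities and $x_{1}+x_{2}+x_{3}\leq2$ for each pair of pants. Boundary coordinates are set to $1/2$. The \emph{center} $(1/2,\dots,1/2)$ satisfies all inequalities strictly.

Choose one of the two summands of \eqref{eq:operator} for each curve. Outside a bounded neighborhood of the hyperplanes defining $r\Delta$ and $[0,r]^{d}$, the product of the fusion tensors is then the indicator function of $r\Delta$ intersected with a coset of a lattice of index $2^{d-g}$. The coset is given by the parity conditions, which are solvable since $\sum_{c}b_{c}$ is even.

Let $C=c_{1}\cup\dots\cup c_{m}$ be a union of disjoint, pairwise non-isotopic curves which are neither contractible nor boundary parallel. Suppose that $w$ is disjoint from $C\times S^{1}$. Expand $w$ into weighted multicurves of the complementary pieces, and let $Z_{n}(w)$ be the resulting state sum with the colors $n=(n_{1},\dots,n_{m})$ of $C$ frozen. For even polynomials $Q_{e}$ we get
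\begin{equation}\label{eq:frozen}
Z\Big(w\prod_{e}Q_{e}(c_{e})\Big)=\sum_{n}Z_{n}(w)\prod_{e}Q_{e}[n_{e}],\qquad Z_{n}(w)=O(r^{d-m}),
\end{equation}
where $Q[n]=Q(-q^{n}-q^{-n})$. For fixed $w$ the bound is uniform in $n$ and $A$, since it only counts terms. For $m=0$ it says $Z(w)=O(r^{d})$.

\section{Annular calculus}\label{sec:annular}

This section is local: everything takes place near one torus $c\times S^{1}$.

\subsection{An integral projector}
Suppose that a link crosses $c\times S^{1}$ in $2j$ points. We move them onto one circle $c\times\{\ast\}$ and draw diagrams on the annulus $c\times[-1,1]\subset\Sigma$, with $S^{1}$ as the height. These diagrams form the annular Temperley--Lieb category.

Let $c^{+}$ and $c^{-}$ be the core curve placed above and below a diagram. Both are natural endomorphisms of the identity functor, and on the empty object they agree. In $\Sigma\times S^{1}$ they always agree, because one can be moved to the other around $S^{1}$. So we work modulo $c^{+}-c^{-}$ and write $c$ for both.

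The morphisms from $0$ to $2j$ have a basis over the polynomials in $c$, given by the $\binom{2j}{j}$ annular cup diagrams $\alpha$. Let $\bar\alpha$ be the reflected cap diagram, and let $G=(\bar\alpha\beta)_{\alpha,\beta}$ be the Gram matrix. Its entries lie in $\Z[\delta,c]$, and by \cite{MaSa}, \cite{CP} we have
\begin{equation}\label{eq:gram}
\det G=\pm\prod_{i=1}^{j}\big(c^{2}-T_{i}(\delta)^{2}\big)^{\binom{2j}{j-i}}.
\end{equation}
We put $D_{j}(c)=\prod_{i=1}^{j}\big(c^{2}-T_{i}(\delta)^{2}\big)$.

\begin{theorem}\label{thm:cut}
The matrix $H=D_{j}(c)G^{-1}$ has entries in $\Z[\delta,c]$. Over $\Q(A)$, and modulo $c^{+}-c^{-}$, we have
\begin{equation}\label{eq:cut}
D_{j}(c)\,\id_{2j}=\sum_{\alpha,\beta}H_{\alpha\beta}\,\alpha\bar\beta.
\end{equation}
\end{theorem}

\begin{proof}
Let $\mathrm{R}$ be the rotation of $2i$ strands by one step. Modulo diagrams with fewer than $2i$ through strands, Kauffman's relation gives
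\[
c^{\pm}=q^{\pm i}\mathrm{R}+q^{\mp i}\mathrm{R}^{-1}.
\]
Over $\Q(A)$, the relation $c^{+}=c^{-}$ thus implies $\mathrm{R}=\mathrm{R}^{-1}$ and $c^{2}=T_{i}(\delta)^{2}$ modulo such diagrams. Since $c$ commutes with all morphisms, we can apply this for $i=j,\dots,1$ in turn. We obtain \eqref{eq:cut} for some matrix $H$ over $\Q(A)[c]$.

Composing with cups and caps kills $c^{+}-c^{-}$ and gives $D_{j}G=GHG$. Hence $H=D_{j}G^{-1}$, and $\det(G)H$ has entries in $\Z[\delta,c]$. By \eqref{eq:gram}, $\det G$ is monic in $c$ up to sign, so the same holds for $H$.
\end{proof}

In particular, \eqref{eq:cut} holds for all but finitely many values of $A$, so it may be used inside $Z$ when $r$ is large. Its right-hand side is disjoint from $c\times S^{1}$, and its coefficients are bounded on the unit circle.

\subsection{Dehn twists near the walls}
The following roots of unity are used until the end of Section \ref{sec:classical}, and in the proof of Proposition \ref{prop:twisted}.

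\begin{convention}\label{con:roots}
We take $A=\xi e^{\pi i/(\ell r)}$, with $\ell$ and $\xi$ as follows, and put $\epsilon=\xi^{\ell^{2}}$.
\[
\begin{array}{c|cccc}
r&\text{odd}&0\bmod4&2\bmod8&6\bmod8\\ \hline
\ell&1&2&4&4\\
\xi&1&e^{\pi i/4}&e^{\pi i/8}&e^{-\pi i/8}\\
\epsilon&1&-1&1&1
\end{array}
\]
In the last three columns $A=e^{\pi ia/(2r)}$ with $a=r/2+1$, $(2+r)/4$ and $(2-r)/4$. These are odd and prime to $r$, as required. In all cases $\xi^{4}$ has order $\ell$. Limits $r\to\infty$ are taken within one column.
\end{convention}

With these choices we have
\begin{equation}\label{eq:walls}
D_{\ell s}(c)\big|_{A=\xi}=\big(T_{\ell}(c)^{2}-4\big)^{s},\qquad 4-T_{\ell}[n]^{2}=4\sin^{2}(2\pi n/r).
\end{equation}
So $D_{\ell s}[n]$ is small exactly near the \emph{walls} $n=0,r/2,r$. We write $z(n)$ for the distance from $n$ to the nearest wall.

\begin{lemma}\label{lem:twist}
Let $s\geq1$ and let $k$ be a non-zero multiple of $32$. There are even polynomials $R$ and $Q$, depending on $r$, with
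\[
A^{k}t_{c}^{k}=R(c)+D_{\ell s}(c)Q(c)
\]
and the following properties.
\begin{enumerate}
\item The degree of $R$ is bounded, and its coefficients are $O(r^{s-1})$.
\item We have $Q[n]=O\big(r^{s}/(1+z(n)^{2}/r)\big)$, uniformly in $n$.
\item There is a continuous function $\psi$ on $(0,\infty)$, with $\int_{0}^{\infty}\psi\neq0$, such that $r^{-s}Q[n]\to\psi(y)$ whenever $z(n)/\sqrt r\to y>0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Even polynomials in $c$ are the Laurent polynomials in $\mu$ which are invariant under $\mu\mapsto\mu^{-1}$, where $c^{2}=\mu+2+\mu^{-1}$. Color $n$ corresponds to $\mu=q^{2n}$. The zeros of $D=D_{\ell s}$ are the $q^{2a}$ with $0<|a|\leq\ell s$. They form $\ell$ clusters: exactly $2s$ of them lie within $O(1/r)$ of each $\ell$th root of unity $\omega$.

Near $\omega$, write $\mu=\omega e^{4\pi iz/(\ell r)}$ and define
\[
h(\mu)=e^{i\kappa z^{2}/r},\qquad\kappa=\pi k/\ell.
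\]
If $n=pr/2+z$ with $p\in\Z$ and $|z|\leq r/4$, then $q^{2n}$ has this form for some $\omega$. Moreover $A^{kn^{2}}=h(q^{2n})$, because $8\ell$ divides $k$. By \eqref{eq:eigen}, $h$ therefore gives the eigenvalues of $A^{k}t_{c}^{k}$.

Put $\nu=\mu-\omega$. Then $h=\exp(r\nu^{2}\phi(\nu))$ with $\phi$ holomorphic and independent of $r$. So for $\nu=O(1/r)$ the $a$th derivative of $h$ is $O(r^{\lfloor a/2\rfloor})$. Let $R_{\omega}$ be the polynomial of degree less than $2s$ interpolating $h$ on the cluster at $\omega$. By Newton's formula, its coefficient of $\nu^{a}$ is $O(r^{\lfloor a/2\rfloor})$.

The clusters stay apart, so the Chinese remainder theorem gives a polynomial of bounded degree, with coefficients $O(r^{s-1})$, that interpolates $h$ on all of them. Averaging it under $\mu\mapsto\mu^{-1}$ gives $R$ and proves (a). The function $(h-R)/D$ has only removable singularities, and we let $Q$ be an even polynomial with the same values at the $q^{2n}$.

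Since $R-R_{\omega}$ vanishes on the cluster, on the arc $|z|\leq r/4$ we have
\[
(h-R)/D=(h-R_{\omega})/D+O(r^{s-1}).
\]
On the circle $|\nu|=r^{-1/2}$ the function $h-R_{\omega}$ is bounded and $|D|$ has order $r^{-s}$. The maximum principle gives the bound $O(r^{s})$ inside this circle. On the rest of the arc we have $|h|=1$ and $R_{\omega}=O(r^{s-1}|\nu|^{2s-2})$, while $|D|$ has order $|\nu|^{2s}$. As $|\nu|$ has order $|z|/r$, this proves (b).

In the variable $y=z/\sqrt r$ the cluster shrinks to $0$, so $R_{\omega}$ converges to the Taylor polynomial of $e^{i\kappa y^{2}}$ of order $2s-1$. With \eqref{eq:walls} we get, for every $\omega$, the limit
\[
\psi(y)=(-16\pi^{2})^{-s}\psi_{s}(y),\qquad
\psi_{s}(y)=y^{-2s}\Big(e^{i\kappa y^{2}}-\sum_{a<s}\frac{(i\kappa y^{2})^{a}}{a!}\Big).
\]
Integration by parts gives $\int_{0}^{\infty}\psi_{s}=\frac{2i\kappa}{2s-1}\int_{0}^{\infty}\psi_{s-1}$. The Fresnel integral $\int_{0}^{\infty}\psi_{0}$ is non-zero, and (c) follows.
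\end{proof}\section{Classical limits}\label{sec:classical}

In this section we show that all four columns of Convention \ref{con:roots} lead to the same functional on $\Sk_{1}(\Sigma)$, and we study it near the walls.

\subsection{The limit functional}
For $x\in\Sk_{1}(\Sigma)$, choose a lift to $\Sk(\Sigma)$. Let $I(x)$ be the limit, along odd $r$, of $(2/r)^{d}$ times its trace on the $\mathrm{SO}(3)$ space of $\Sigma$. For a bracelet this trace is a Riemann sum over odd colorings of a pants decomposition containing its curves. Thus the limit exists, does not depend on the lift, and is given by
\begin{equation}\label{eq:I}
I\Big(\prod_{c}T_{a_{c}}(c)\Big)=\int_{\Delta}\prod_{c}(-1)^{a_{c}}2\cos(2\pi a_{c}x_{c})\,dx.
\end{equation}
In particular, boundary curves act by $2$. Traces vanish on commutators, and the first-order term of a commutator is a non-zero multiple of the Goldman bracket \cite{BFK}. Hence
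\begin{equation}\label{eq:poisson}
I(\{x,y\})=0.
\end{equation}

Threading every component of a link by $T_{\ell}$ defines a linear map
\[
\Fr\colon\Sk_{\epsilon}(M)\to\Sk_{\xi}(M)
\]
whenever $\xi^{4}$ has order $\ell$ and $\epsilon=\xi^{\ell^{2}}$, see \cite{BW} and \cite{Le}. Here $T_{\ell}$ is the character of the Frobenius twist of the vector representation, as in \cite[Section 3A]{STWZ}.

We call a function \emph{piecewise continuous} if it is a finite sum of functions that are continuous on a closed polytope and zero outside it.

\begin{lemma}\label{lem:limit}
Let $w\in\Sk(\Sigma\times S^{1})$ be even.
\begin{enumerate}
\item If $w$ specializes to $\Fr(x)$ at $A=\xi$, with $x$ even, then $r^{-d}Z(w)\to2^{g-d}I(\bar x)$.
\item If $w$ is disjoint from $C\times S^{1}$, then there are piecewise continuous functions $F_{a}$ on $[0,1]^{m}$, for $a\in(\Z/2\ell)^{m}$, such that
\[
r^{m-d}Z_{n}(w)=F_{n\bmod2\ell}(n/r)+O(1/r)
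\]
whenever $n/r$ is outside an $O(1/r)$-neighborhood of finitely many hyperplanes.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $q^{an}=\xi^{2an}e^{2\pi ian/(\ell r)}$. So on each residue class modulo $2\ell$, the state sums of Section \ref{sub:state} are Riemann sums of smooth functions over $\Delta$, or over the fibers of $\Delta\to[0,1]^{m}$. These fibers vary continuously over the image polytope. This gives (b), where the exceptional hyperplanes come from the inequalities that involve only frozen coordinates.

For (a), multiples of $A-\xi$ contribute $O(r^{d-1})$ by \eqref{eq:frozen}. So we may assume that $x=\prod_{c}(a_{c},b_{c})_{T}$ and $w=\prod_{c}(\ell a_{c},\ell b_{c})_{T}$. For $\ell=1$ the claim follows directly from \eqref{eq:operator} and \eqref{eq:I}. For even $\ell$ the shifts $\ell b_{c}$ do not affect parities, and $\xi^{2\ell}=-1$. Up to $O(1/r)$, the curve $c$ therefore contributes
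\[
\epsilon^{a_{c}b_{c}}(-1)^{a_{c}n_{c}}2\cos(2\pi a_{c}n_{c}/r).
\]
The curves with odd $a_{c}$ bound a union of pairs of pants, and the sum of the $n_{c}-1$ around each pair of pants is even. Hence $\prod_{c}(-1)^{a_{c}n_{c}}=\prod_{c}(-1)^{a_{c}}$. Now compare Lemma \ref{lem:span} with \eqref{eq:I}.
\end{proof}

The functional $I$ is not positive on bracelets. We use the following lemma instead.

\begin{lemma}\label{lem:pi}
If $x\in\Sk_{1}(\Sigma)$ has rational coefficients and $\tau(x)\neq0$, then $I(x)\neq0$.
\end{lemma}

\begin{proof}
Let $P$ be a rational polytope and $a$ an integer vector. If $a\cdot y$ is constant on $P$, then $\int_{P}e^{2\pi ia\cdot y}dy$ is algebraic. Otherwise, Stokes' formula writes it as $\pi^{-1}$ times an algebraic linear combination of such integrals over facets. By induction it then lies in $\pi^{-1}\overline{\Q}[\pi^{-1}]$. So \eqref{eq:I} gives
\[
I(x)\in I(1)\tau(x)+\pi^{-1}\overline{\Q}[\pi^{-1}].
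\]
Since $I(1)$ is a positive rational number and $\pi$ is transcendental, the claim follows.
\end{proof}

\subsection{Loops crossing a multicurve}\label{sub:loops}
Let $C=c_{1}\cup\dots\cup c_{m}$ cut $\Sigma$ into pieces $\Sigma_{i}$, with $m\geq1$.

\begin{definition}
A loop $\gamma$ is \emph{reduced} for $C$ if it crosses each $c_{e}$ transversally $s_{e}\geq1$ times, and none of its arcs in a piece $\Sigma_{i}$ can be homotoped into $\partial\Sigma_{i}$ relative to its endpoints.
\end{definition}

Fix such a loop. For a matrix $X$ let $X_{0}$ be its traceless part. An arc of $\gamma$ determines the holonomies $X,X'$ of the boundary curves at its two ends, based at a point of the arc. Define
\[
L_{i}=\prod_{\text{arcs in }\Sigma_{i}}\tr(X_{0}X_{0}')\in\Sk_{1}(\Sigma_{i}).
\]
Let $\mathcal{A}\subset\Sk_{1}(\Sigma)$ be the subalgebra spanned by the bracelets disjoint from $C$.

\begin{lemma}\label{lem:average}
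There is $W\in\mathcal{A}$ such that, for all polynomials $p$ in the $c_{e}$,
\[
I\Big(\tr(\gamma)^{2}\prod_{e}(c_{e}^{2}-4)^{s_{e}}\,p\Big)=I(Wp).
\]
Modulo the ideal of $\mathcal{A}$ generated by the $c_{e}^{2}-4$, it is a non-zero scalar multiple of $\prod_{i}L_{i}$.
\end{lemma}

\begin{proof}
We treat one curve $c=c_{e}$ at a time, with $s=s_{e}$. Let $X$ be its holonomy, with eigenvalues $\lambda^{\pm1}$. Let $V=\C^{2}$, with symplectic form $\langle\,,\rangle$ and dual tensor $\Omega\in V\otimes V$.

The function $\tr(\gamma)^{2}$ is a contraction of holonomies in which $2s$ strands cross $c$, and we may assume that they do so at one point. For an equivariant polynomial $B(X)\in\mathrm{End}(V^{\otimes2s})$, let $[B]$ be the function obtained by inserting $B$ at that point. Let $J$ be the Lie algebra action of $X_{0}$ on $V^{\otimes2s}$. By Goldman's description of twist flows \cite{Gol}, $\{c,[B]\}$ is a non-zero constant times $[JB]$. Since $\{c,p\}=0$, equation \eqref{eq:poisson} gives $I([JB]p)=0$.

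The eigenvalues of $J$ are $a(\lambda-\lambda^{-1})$ with $|a|\leq s$. So we may replace $(c^{2}-4)^{s}$ by
\[
B=\prod_{a=1}^{s}\big(c^{2}-4-J^{2}/a^{2}\big)=(\lambda-\lambda^{-1})^{2s}\sum_{\eta}P_{\eta_{1}}\otimes\dots\otimes P_{\eta_{2s}}.
\]
Here $P_{\pm}$ are the eigenprojections of $X$, and $\eta$ runs over the sequences of $s$ plus and $s$ minus signs. Putting $E=X-\lambda^{-1}$, one checks in an eigenbasis that
\[
(\lambda-\lambda^{-1})^{2}\,P_{+}\otimes P_{-}=(E\otimes1)\Omega\cdot\langle E\,\cdot\,,\,\cdot\,\rangle.
\]
Match each plus sign of $\eta$ with a minus sign. The corresponding summand of $B$ becomes a product of $s$ cups and $s$ caps, all decorated by $E$, and no strand crosses $c$ any more. Averaging under $\lambda\mapsto\lambda^{-1}$ turns the coefficients into polynomials in $c$. Doing this for every $e$ gives $W$.

Modulo $c^{2}-4$ we may set $\lambda=\pm1$, so that $E=X_{0}$ is nilpotent. The nilpotent cone is reduced, and is parametrized by $X_{0}=v\langle\,\cdot\,,v\rangle$. On each side of $c$, the cups or caps therefore give the tensor $v^{\otimes2s}$, up to a sign independent of $\eta$. An arc with vectors $v,v'$ at its ends then contributes $\langle v,v'\rangle^{2}=-\tr(X_{0}X_{0}')$. Thus $W\equiv\pm\prod_{e}\binom{2s_{e}}{s_{e}}\prod_{i}L_{i}$.
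\end{proof}

For $W\in\mathcal{A}$, integrating \eqref{eq:I} over the fibers of $\Delta\to[0,1]^{m}$ gives a piecewise continuous \emph{density} $F_{W}$ on $[0,1]^{m}$. Multiplying $W$ by $c_{e}$ multiplies $F_{W}$ by $-2\cos(2\pi x_{e})$, and densities are multiplicative over the pieces $\Sigma_{i}$.

\begin{proposition}\label{prop:density}
Let $W$ be as in Lemma \ref{lem:average}, and let $x\to x^{0}\in\{0,1/2,1\}^{m}$. Then $F_{W}(x)$ converges. The limit is non-zero if $x^{0}$ is the center, and zero otherwise.
\end{proposition}

\begin{proof}
The densities of multiples of $c_{e}^{2}-4$ tend to zero, so we may replace $W$ by $\prod_{i}L_{i}$.

\textit{The center.} This point is interior to the image of $\Delta$, and the limit is $\prod_{i}I(L_{i})$, with $I$ taken for the pieces. By Lemma \ref{lem:pi} it suffices to show $\tau(L_{i})\neq0$. Set the boundary curves of $\Sigma_{i}$ equal to $2$. For a given arc, change the signs of $X,X'$ so that both have trace $2$. Then
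\[
\tr(XX'^{\pm1})=2\pm\tr(X_{0}X_{0}').
\]
At a complete hyperbolic structure of finite area, $X$ and $X'$ are parabolic. Their fixed points differ because $\gamma$ is reduced, so $\tr(X_{0}X_{0}')\neq0$. For one of the two signs the left-hand side is thus less than $2$. There are no elliptic elements, so it is negative. By Proposition \ref{prop:thurston}, $-\tr(XX'^{\pm1})$ is then a positive element. Up to sign, each factor of $L_{i}$ is therefore $2$ plus a positive element, and $\tau(L_{i})\neq0$.

\textit{The other points.} Let $x^{0}_{e}\in\{0,1\}$, and let $\Sigma_{i}$ be adjacent to $c_{e}$. It contains an arc of $\gamma$. We show that its factor tends to zero.

If $\chi(\Sigma_{i})\leq-2$, consider the pair of pants of $\Sigma_{i}$ at $c_{e}$. One of its other two sides is an interior curve of $\Sigma_{i}$ which is distinct from the third side. The coordinate of this curve is confined to an interval of length at most $2|x_{e}-x_{e}^{0}|$. So the volume of the fiber tends to zero.

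If $\Sigma_{i}$ is a pair of pants, then either its inequalities fail near $x^{0}$, or its boundary curves tend to $(-2,-2,-2)$ or to a permutation of $(-2,2,2)$. These are characters of central representations, where $X_{0}=0$ and so $L_{i}=0$.

If $\Sigma_{i}$ is a one-holed torus, then $c_{e}+2=0$ is the reduced equation of the reducible characters. They come from diagonal representations, where again $X_{0}=0$. So $L_{i}$ is divisible by $c_{e}+2$, which tends to zero.
\end{proof}

\section{Infinite order}\label{sec:main}

\subsection{The main theorem}
Let $\Sigma^{\ast}$ be $\Sigma$ with one more hole. Up to a twist around this hole, a loop $\gamma$ in $\Sigma$ defines a class $\Push(\gamma)\in\Mod(\Sigma^{\ast})$.

\begin{theorem}\label{thm:main}
Let $\chi(\Sigma_{g,b})<0$ and let $f\in\Mod(\Sigma_{g,b})$ have a pseudo-Anosov part. If $g\geq2$, assume that the image of $f$ in $\Mod(\Sigma_{g,0})$ has no pseudo-Anosov part. Then $f$ is expanding, and hence satisfies the AMU conjecture.
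\end{theorem}

\begin{corollary}
The AMU conjecture for $\mathrm{SU}(2)$ and $\mathrm{SO}(3)$ holds for $g\leq1$, and for surface braids in every genus. For $g\geq2$, the conjecture for $\Sigma_{g,0}$ implies the conjecture for all $\Sigma_{g,b}$.
\end{corollary}

\begin{proof}
If the image of $f$ in $\Mod(\Sigma_{g,0})$ has a pseudo-Anosov part and $g\geq 2$, give all holes color $1$. Otherwise apply Theorem \ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We reduce to three statements which are proved below. By Lemma \ref{lem:basic}, we may fill holes as long as the Euler characteristic stays negative and a pseudo-Anosov part remains. If we reach $\Sigma_{1,1}$, then Lemma \ref{lem:torus} applies. Otherwise we stop at a surface $\Sigma^{\ast}$ with $\chi(\Sigma)<0$, and the image of $f$ in $\Mod(\Sigma)$ has no pseudo-Anosov part.

After taking a power and discarding boundary twists, this image is a multitwist $t=\prod_{e}t_{c_{e}}^{k_{e}}$ along some $C$, with all $k_{e}\neq0$. By the Birman exact sequence, $f=\Push(\gamma)t$.

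The extra hole sweeps out a section of the mapping torus of $t$, and homotopic sections give conjugate classes. Choose the section to meet the tori swept out by $C$ as few times as possible. These tori cut the mapping torus into the products $\Sigma_{i}\times S^{1}$. If the projection of an arc to $\Sigma_{i}$ could be homotoped into the boundary, then a homotopy of the $\Sigma_{i}$-coordinate would remove two intersections. So there is no such arc.

If the section misses the torus of $c_{e}$, then $f$ preserves $c_{e}$. Cancelling $t_{c_{e}}^{k_{e}}$ affects neither being expanding nor having a pseudo-Anosov part, and we start again with a smaller $C$. This process ends in one of two ways.

If $C$ is empty, then $f=\Push(\gamma)$. The loop $\gamma$ is not homotopic to a power of a simple loop, since otherwise $f$ would be a multitwist. Now apply Proposition \ref{prop:push}.

Otherwise $\gamma$ is reduced for $C$. The section for $f^{32}$ is the lift of our section to the $32$-fold cyclic cover. Its arcs have the same projections, so it is again reduced. Now apply Proposition \ref{prop:twisted} to $f^{32}$.
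\end{proof}

\subsection{Pushing across a multitwist}
Let $K\subset\Sigma\times S^{1}$ be the graph of $\gamma$, with any framing, and let $K_{n}$ be $K$ with color $n$. Express $t$ as a polynomial in the $c_{e}$ and place it at the base point of $S^{1}$. Up to a root of unity and the normalization of $Z$, the number $Z(K_{n}t)$ is then the trace of $\Push(\gamma)t$ with color $n$ on the extra hole. For fixed $n$ the dimension of this representation is $O(r^{d})$, by \eqref{eq:frozen} for a constant loop. As in \cite{MS} and \cite{DK}, it suffices to find a trace that exceeds the dimension.

\begin{proposition}\label{prop:twisted}
Let $\gamma$ be reduced for $C$, and let $t=\prod_{e}t_{c_{e}}^{k_{e}}$ with the $k_{e}$ non-zero multiples of $32$. Put $s=\sum_{e}s_{e}$. Then, for the roots of Convention \ref{con:roots},
\[
r^{-(d+s-m/2)}\big|Z\big(T_{\ell}(K)^{2}\,t\big)\big|
\]
has a non-zero limit. In particular, $\Push(\gamma)t$ is expanding.
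\end{proposition}

\begin{proof}
We have $T_{\ell}(K)^{2}=K_{2\ell+1}-K_{2\ell-1}+2K_{1}$ and $s\geq m\geq1$, so the second claim follows from the first.

\textit{Expanding the twist.} Put $D_{e}=D_{\ell s_{e}}(c_{e})$. By Lemma \ref{lem:twist} we may replace $t$ by $\prod_{e}(R_{e}+D_{e}Q_{e})$. Consider the term in which $D_{e}Q_{e}$ is chosen exactly for $e$ in a subset $U$.

The skein $T_{\ell}(K)^{2}$ is a combination of even cables of $K$, each crossing $c_{e}\times S^{1}$ in $2j\leq2\ell s_{e}$ points, and $D_{j}(c_{e})$ divides $D_{e}$. By Theorem \ref{thm:cut}, the factors $D_{e}$ allow us to cut along the tori indexed by $U$. The polynomials $Q_{e}(c_{e})$ are unaffected, as they lie at a different height.

Now expand the remaining $R_{e}$ into monomials and apply \eqref{eq:frozen} to the curves indexed by $U$. Lemma \ref{lem:twist}.(b) gives $\sum_{n}|Q_{e}[n]|=O(r^{s_{e}+1/2})$. So the term is
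\[
O\Big(r^{d-|U|}\prod_{e\in U}r^{s_{e}+1/2}\prod_{e\notin U}r^{s_{e}-1}\Big)=O\big(r^{d+s-m+|U|/2}\big).
\]
Only $U=\{1,\dots,m\}$ can contribute to the limit.

\textit{The leading term.} Let $w$ be the skein obtained by cutting $T_{\ell}(K)^{2}\prod_{e}D_{e}$ along all tori. It is defined over $\C[A^{\pm1}]$, so Lemma \ref{lem:limit}.(b) applies to it. Let $F$ be the average of the resulting functions $F_{a}$. For a function $F$ on $[0,1]^{m}$ and $x\in(0,1/4)^{m}$, put
\[
F^{\sharp}(x)=\sum_{x'}F(x'),\qquad x'_{e}\in\{x_{e},\ 1/2-x_{e},\ 1/2+x_{e},\ 1-x_{e}\}.
\]
The normalized leading term is
\[
r^{-m/2}\sum_{n}r^{m-d}Z_{n}(w)\prod_{e}r^{-s_{e}}Q_{e}[n_{e}].
\]
This is a Riemann sum in the variables $y_{e}=z(n_{e})/\sqrt r$. Its summand is $O\big(\prod_{e}(1+y_{e}^{2})^{-1}\big)$, and the exceptional neighborhoods of hyperplanes have width $O(r^{-1/2})$ in these variables. By Lemma \ref{lem:twist}.(c) and dominated convergence, it tends to
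\begin{equation}\label{eq:leading}
\int_{(0,\infty)^{m}}\Big(\lim_{\varepsilon\searrow0}F^{\sharp}(\varepsilon y)\Big)\prod_{e}\psi_{e}(y_{e})\,dy.
\end{equation}

\textit{Identifying $F^{\sharp}$.} Let $p$ be a polynomial in $m$ variables. Then
\[
Z\Big(w\,p\big(4-T_{\ell}(c_{e})^{2}\big)\Big)=Z\Big(T_{\ell}(K)^{2}\prod_{e}D_{e}\cdot p\big(4-T_{\ell}(c_{e})^{2}\big)\Big).
\]
By \eqref{eq:walls}, the skein on the right specializes to $\Fr\big(K^{2}\prod_{e}(c_{e}^{2}-4)^{s_{e}}\cdot p(4-c_{e}^{2})\big)$. Divide by $r^{d}$. Apply Lemma \ref{lem:limit}.(b) on the left, and Lemmas \ref{lem:limit}.(a) and \ref{lem:average} on the right. We obtain
\[
\int_{[0,1]^{m}}F(x)\,p\big(4\sin^{2}(2\pi x_{e})\big)\,dx=2^{g-d}\int_{[0,1]^{m}}F_{W}(x)\,p\big(4\sin^{2}(2\pi x_{e})\big)\,dx.
\]
These test functions are dense in the continuous functions on $[0,1/4]^{m}$, so $F^{\sharp}=2^{g-d}F_{W}^{\sharp}$ almost everywhere. By Proposition \ref{prop:density}, the integral \eqref{eq:leading} equals
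\[
2^{g-d+m}\,F_{W}(1/2,\dots,1/2)\prod_{e}\int_{0}^{\infty}\psi_{e},
\]
and this is non-zero.
\end{proof}

\subsection{The remaining cases}
Without twists we need different roots of unity. The next proof combines a limit from \cite{MS} with positivity.

\begin{proposition}\label{prop:push}
If $\gamma$ is not homotopic to a power of a simple loop, then $\Push(\gamma)$ is expanding.
\end{proposition}

\begin{proof}
Glue a one-holed torus to each boundary component of $\Sigma$. The hypothesis on $\gamma$ persists. By factorization, every eigenvalue for the new surface occurs for some odd coloring of the old one. So we may assume that $\Sigma$ is closed.

By Bertrand's postulate there is a prime $\theta\in(\sqrt r,4\sqrt r]$ not dividing $r$. Take $A=e^{\pi i\theta/(2r)}$ for even $r$, and $A=e^{\pi i\theta/r}$ for odd $r$. Then $A\to1$. Consider an even weighted multicurve $w$. If some $a_{c}$ is non-zero, then the sum over $n_{c}$ is a geometric series of size $O(|q^{2a_{c}}-1|^{-1})=O(\sqrt r)$. Thus $Z(w)=O(r^{d-1/2})$. If all $a_{c}$ vanish, then $Z(w)/Z(\emptyset)\to2^{d}$. By Lemma \ref{lem:span} we get $Z(w)/Z(\emptyset)\to\tau(\bar w)$ for every even skein $w$.

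Give the extra hole color $3$, so that $K_{3}=K^{2}-1$. The trace of $\Push(\gamma^{k})$ divided by the dimension then tends, in absolute value, to
\[
\big|\tau\big(\tr(\gamma^{k})^{2}\big)-1\big|\big/3.
\]
So it suffices to show $\tau(\tr(\gamma^{k})^{2})>4$ for $k=1$ or $k=2$. Suppose not, and let $x=\pm\tr(\gamma)$ be positive. Since $x^{4}=\tr(\gamma^{2})^{2}+4\tr(\gamma)^{2}-4$, we get $\tau(x^{4})\leq16$.

Now $x>2$ at any hyperbolic structure, so $x$ is not a constant and contains a non-empty bracelet $\vartheta$. If $x-\vartheta$ contains another bracelet $\vartheta'$, possibly empty or equal to $\vartheta$, then
\[
\tau(x^{4})\geq\tau(\vartheta^{4})+6\tau(\vartheta^{2})\tau(\vartheta'^{2})+\tau(\vartheta'^{4})\geq6+12+1.
\]
If $\vartheta$ involves two curves, then $\tau(x^{4})\geq36$. Hence $x=T_{a}(c)$ for a simple closed curve $c$. Pinching $c$ makes the geodesic of $\gamma$ arbitrarily short. By the collar lemma $\gamma$ is a power of a simple loop, a contradiction.
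\end{proof}

The last lemma is due to Santharoubane \cite{San12} for odd $r$. As in that paper and in \cite{AMU}, we approximate the action on homology.

\begin{lemma}\label{lem:torus}
Every pseudo-Anosov class of $\Sigma_{1,1}$ is expanding.
\end{lemma}

\begin{proof}
Let $c$ and $c'$ meet once, and let $u_{n}$ be the basis vector in which $c$ has color $n$. The operator $c'$ sends $u_{n}$ to a non-zero multiple of $u_{n+1}$ plus a multiple of $u_{n-1}$, omitting inadmissible colors. We first find an invariant plane on which $t_{c}\neq t_{c'}$, and on which the ratio of the eigenvalues of $t_{c}$ tends to $1$.

For odd $r$, take boundary color $r-4$ and $A=e^{\pi i/r}$. The whole space is a plane, with basis $u_{(r-3)/2},u_{(r-1)/2}$, and the ratio is $A^{-2}$. The operator $c'$ commutes with $t_{c'}$ and is not diagonal, so $t_{c}\neq t_{c'}$.

For even $r$, take boundary color $r-5$. Then a basis is given by the $u_{r/2+z}$ with $|z|\leq2$. Let $J$ and $J'$ be the operators of $c$ and $c'$ with the invertible color $r-1$. Up to scalars, $J$ acts by $(-1)^{z}$ and $J'$ is an involution exchanging $z$ and $-z$. They commute, and their joint eigenspaces have dimensions $2,1,1,1$.

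By \eqref{eq:eigen}, conjugation by $t_{c}$ fixes $J$ and sends $J'$ to a multiple of $JJ'$, and symmetrically for $t_{c'}$. So the two-dimensional eigenspace is invariant. It is spanned by $u_{r/2}$ and a combination of the $u_{r/2\pm2}$, and the ratio is $-A^{4}$. This tends to $1$ for $A=e^{\pi ia/(2r)}$, where $a$ is the odd one of $r/2+1$ and $r/2+2$. The operator $c'^{2}$ preserves the plane and is not diagonal, so again $t_{c}\neq t_{c'}$.

Rescale the two twists by a common root of unity to get $X,Y\in\mathrm{SL}_{2}(\C)$ with $\tr X=\tr Y\to2$. The braid relation and the Cayley--Hamilton identity give
\[
0=XYX-YXY=\big(\tr(XY)-1\big)(X-Y),
\]
so $\tr(XY)=1$. The trace of any word in $X,Y$ is a polynomial in these three traces. It therefore converges to the trace of the corresponding class on $H_{1}(\Sigma_{1,1};\Z)$, for which the three traces are $2,2,1$. For a pseudo-Anosov class this limit has absolute value greater than $2$.
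\end{proof}

\end{document}
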